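\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\srank}{\mathrm{srank}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\sym}{\mathsf{s}}
\newcommand{\alt}{\mathsf{a}}

\title{Tensor slice rank and the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in characteristic $p>0$ the group algebra of the symmetric group $S_n$, for large $n$, has an ideal with cube zero and codimension at most $e^{-c_p n}\, n!$. Hence the multiplication tensor of $S_n$ has exponentially small relative slice rank, and the largest tricolored product-free set in $S_n$ has size $e^{-\Theta(n)}\, n!$.
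As an application, we show that large symmetric and alternating groups, and their powers, give no nontrivial bound on the exponent $\omega$ of matrix multiplication in the Cohn--Umans framework. Together with a known result on groups of Lie type, this shows that triple product constructions in finite simple groups cannot prove $\omega = 2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Tensors of groups}
Let $\F$ be a field and $X$ a finite set. A {\it $d$-tensor} is a function $T : X^d \to \F$. Its {\it slice rank} $\srank(T)$ is the least number of terms needed to write $T$ as a sum of functions
$$
f(x_i) \cdot h(x_1, \ldots, x_{i-1}, x_{i+1}, \ldots, x_d),
$$
where $i$ may vary from term to term. Tao \cite{tao} introduced this rank to recast the work of Croot--Lev--Pach \cite{clp} and Ellenberg--Gijswijt \cite{eg} on the cap set problem.

For a finite group $G$ and $d \ge 3$, the {\it multiplication tensor} $T^d_G : G^d \to \F$ is
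$$
T^d_G(g_1, \ldots, g_d) :=
\begin{cases}
1, & \text{ if } g_1 \cdots g_d = 1,\\
0, & \text{ otherwise}.
\end{cases}
$$
The slice rank method has two halves. The first is a lower bound for tensors with a prescribed support, such as diagonal tensors \cite{tao}, or tensors in echelon form, which Amanov and Yeliussizov \cite{ay} treated using Cayley's first hyperdeterminant. The second is an upper bound far below the trivial one, $\srank(T^d_G) \le |G|$. The second half decides to which groups the method applies.

Such upper bounds are known for abelian groups of bounded exponent \cite{bccgnsu}, for many nilpotent groups and their extensions \cite{petrov, bccgu}, and for high powers of a fixed group \cite{sawin}. In these results the saving comes from a normal $p$-subgroup or from a direct product with many factors. The symmetric group has neither.

\subsection{Bounding the slice rank of the symmetric group}
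Our main result shows that the method nevertheless applies to $S_n$, in every positive characteristic.

\begin{theorem}[=Theorem~\ref{main}]\label{intro1}
For every prime $p$ there is $c_p > 0$ such that the following holds for all sufficiently large $n$. If $\F$ has characteristic $p$, then $\F[S_n]$ has a two-sided ideal $J$ with
$$
J^3 = 0, \qquad \codim J \le e^{-c_p n}\, n!.
$$
In particular, $\srank(T^d_{S_n}) \le 3 e^{-c_p n}\, n!$ for all $d \ge 3$. One can take $c_2 = 1/760$.
\end{theorem}

We obtain $J$ by intersecting an ideal generated by Young symmetrizers with an ideal generated by antisymmetrizers, using shapes that are typical for the Plancherel measure. A nonzero product of three generators forces an inequality between their shapes. The limit shape of random Young diagrams violates this inequality near its edge. In the resulting bound, permutations with atypical increasing subsequences play the role that monomials of low degree play for cap sets.

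\subsection{Colored product-free sets}
A {\it tricolored product-free set} of size $N$ in $G$, also called a multiplicative matching, is a collection of triples $(x_i, y_i, z_i) \in G^3$, $i \in [N] := \{1, \ldots, N\}$, such that
$$
x_i\, y_j\, z_k = 1 \iff i = j = k.
$$
Denote by $M(G)$ the largest size of such a set. We determine the order of $\log(n!/M(S_n))$.

\begin{theorem}[=Theorem~\ref{match}]\label{intro2}
For large $n$ we have
$$
e^{-(2 - \log 2 + o(1))n}\, n! \le M(S_n) \le e^{-n/800}\, n!.
$$
\end{theorem}

The lower bound combines known constructions, and the new part is the upper bound. It extends to the noncommutative version of the colored sum-ordered sets of \cite{ay}. It also gives a Roth-type theorem for permutations: for large $n$, every subset of $S_n$ of density greater than $e^{-n/1600}$ contains distinct $x,y,z$ with $xz = y^2$, see Corollary~\ref{roth}.

The earlier approaches to such equations in $S_n$ that we know of are analytic. Gowers' mixing inequality \cite{gowers} saves a power of $n$ in $A_n$. The equation $xz = y^2$ was studied by Sanders \cite{sanders} in general finite groups, and by Keevash and Lifshitz \cite{kl} in $S_n$ via hypercontractivity. To our knowledge, no saving exponential in $n$ was known.

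\subsection{Matrix multiplication}
Cohn and Umans \cite{cu} proposed to bound the exponent $\omega$ of matrix multiplication by embedding matrix products into group algebras. In the general form of the method \cite{cksu}, one looks for triples of subsets $X_i, Y_i, Z_i \subseteq G$ with the {\it simultaneous triple product property} (STPP, see Def.~\ref{defstpp}). These satisfy
\begin{align}\label{cuineq}
\sum_i \left(|X_i|\, |Y_i|\, |Z_i|\right)^{\omega/3} \le \sum_{\chi} \chi(1)^{\omega},
\end{align}
where $\chi$ runs over the irreducible complex characters of $G$. For a single triple, one speaks of the {\it triple product property} (TPP).

Symmetric groups have been candidates from the start: they contain TPP triples of sets of size $(n!)^{1/2 - o(1)}$ \cite{cu}. Blasiak, Church, Cohn, Grochow and Umans \cite{bccgu} proved that three Young subgroups cannot give a nontrivial bound on $\omega$, which left open the case of arbitrary subsets. Blasiak, Cohn, Grochow, Pratt and Umans \cite{bcgpu} later ruled out TPP triples in groups of Lie type as a route to $\omega = 2$. Their argument needs the nontrivial representations to be large and does not cover alternating groups. We settle the case of arbitrary subsets, allowing also powers and wreath products.

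\begin{theorem}[=Theorem~\ref{barrier}]\label{intro3}
There is $n_0$ such that the following holds for all $n \ge n_0$, $m \ge 1$ and all groups $A_n^m \le G \le S_n \wr S_m$. For every STPP construction in $G$, the inequality \eqref{cuineq} is true with any real number $t \ge 2$ in place of $\omega$. Thus it gives no upper bound on $\omega$.
\end{theorem}

It follows that for some absolute $\varepsilon > 0$, no TPP triple in any finite simple group gives a bound better than $\omega \le 2 + \varepsilon$, see Corollary~\ref{simple}.

\section{Nilpotent ideals and slice rank}

All ideals are two-sided. We first record how an ideal with cube zero bounds the slice rank. This is the group algebra form of the polynomial method, cf.\ \cite{petrov, bccgu, sawin}.

\begin{proposition}\label{ideal}
Let $J \subseteq \F[G]$ be an ideal with $J^3 = 0$. Then $\srank(T^d_G) \le 3 \codim J$ for all $d \ge 3$.
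\end{proposition}
\begin{proof}
Let $r = \codim J$ and let $\rho$ be a linear projection of $\F[G]$ onto $J$. Then $u - \rho(u) = \sum_{j = 1}^r \phi_j(u)\, e_j$ for some linear forms $\phi_j$ and elements $e_j \in \F[G]$. Since $\rho(g_1)\rho(g_2)\rho(g_3) = 0$, we have
$$
g_1 g_2 g_3 = (g_1 - \rho(g_1))\, g_2 g_3 + \rho(g_1)\, (g_2 - \rho(g_2))\, g_3 + \rho(g_1) \rho(g_2)\, (g_3 - \rho(g_3)).
$$
Multiply by $g_4 \cdots g_d$ and take the coefficient of the identity. The left side becomes $T^d_G$. The $i$-th term on the right becomes a sum of $r$ functions, each equal to $\phi_j(g_i)$ times a function of the other variables.
\end{proof}

The next statement transfers such an ideal from $S_n$ to larger groups. Similar arguments for powers and normal subgroups appear in \cite{bccgnsu, bccgu}.

\begin{proposition}[Powers and extensions]\label{extend}
Let $n \ge 7$ and $\epsilon \le 1/2$. Suppose $\F[S_n]$ has an ideal with cube zero and codimension at most $\epsilon\, n!$. If a finite group $G$ has a normal subgroup isomorphic to $A_n^m$, then $\F[G]$ has an ideal with cube zero and codimension at most $(3\epsilon^{1/3})^m |G|$.
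\end{proposition}
\begin{proof}
Intersecting the given ideal with $\F[A_n]$, we get an ideal $J_0$ of $\F[A_n]$ with cube zero and codimension at most $2\epsilon |A_n|$. It is stable under conjugation by $S_n$.

For $I \subseteq [m]$, let $J_I \subseteq \F[A_n]^{\otimes m} = \F[A_n^m]$ be the tensor product with $J_0$ in the positions of $I$ and $\F[A_n]$ elsewhere. Put
$$
K = \sum_{|I| > 2m/3} J_I.
$$
Any three subsets of $[m]$ of size greater than $2m/3$ have a common element, so $K^3 = 0$. Extend a basis of $J_0$ to a basis of $\F[A_n]$. A tensor product of $m$ basis vectors lies in $K$ unless at least $m/3$ of its factors are outside $J_0$. Hence
$$
\codim K \le \sum_{j \ge m/3} \binom{m}{j} (2\epsilon)^j\, |A_n|^m \le 2^m (2\epsilon)^{m/3} |A_n|^m \le (3\epsilon^{1/3})^m |A_n|^m.
$$

For $n \ge 7$ we have $\mathrm{Aut}(A_n^m) = S_n \wr S_m$, and this group preserves $K$. So $gK = Kg$ for all $g \in G$. Therefore $K\,\F[G]$ is an ideal with cube $K^3\, \F[G] = 0$. It is the direct sum of the spaces $Kg$ over coset representatives $g$ of $A_n^m$, so its codimension is $[G : A_n^m] \codim K$.
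\end{proof}

\section{Young symmetrizers}\label{secyoung}

In this section $\F$ has characteristic $p > 0$. We construct ideals of $\F[S_n]$ with cube zero and express a bound on their codimension through the Plancherel measure.

\subsection{Set partitions}
The {\it shape} of a set partition $P$ of $[n]$ is the partition $\lambda \vdash n$ formed by the sizes of its blocks. We write $\lambda'$ for the conjugate partition and put
$$
L_k(\lambda) := \lambda_1 + \cdots + \lambda_k, \qquad \text{ so that } \qquad L_k(\lambda') = \sum_i \min(\lambda_i, k).
$$

\begin{definition}
Let $S_P \le S_n$ be the Young subgroup preserving each block of $P$. The {\it symmetrizer} and the {\it antisymmetrizer} of $P$ are
$$
\sym_P := \sum_{h \in S_P} h, \qquad \alt_P := \sum_{h \in S_P} \sgn(h)\, h.
$$
Set partitions $P, Q$ are {\it transversal} if every block of $P$ meets every block of $Q$ in at most one point.
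\end{definition}

For $g \in S_n$ we have $g\, \sym_P\, g^{-1} = \sym_{gP}$ and $g\, \alt_P\, g^{-1} = \alt_{gP}$. The two vanishing rules below are classical, cf.\ \cite{james}.

\begin{lemma}\label{rules}
(i) If $P$ and $Q$ are not transversal, then $\sym_P\, \alt_Q = \alt_Q\, \sym_P = 0$.

(ii) If a block of $P$ and a block of $R$ have at least $p$ common points, then $\sym_P\, \sym_R = 0$.
\end{lemma}
\begin{proof}
(i) There is a transposition $\sigma \in S_P \cap S_Q$. Splitting into cosets of $\{1, \sigma\}$ gives $\sym_P = u(1 + \sigma)$ and $\alt_Q = (1 - \sigma)v$ for some $u, v \in \F[S_n]$, and $(1 + \sigma)(1 - \sigma) = 0$. The other order is similar.

(ii) The order of $H = S_P \cap S_R$ is divisible by $p$. Let $\widehat{H} = \sum_{h \in H} h$. Then $\sym_P = u\widehat{H}$ and $\sym_R = \widehat{H}v$ for some $u,v$, and $\widehat{H}^2 = |H| \widehat{H} = 0$.
\end{proof}

\subsection{Products of three}
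The following criterion is the key step.

\begin{proposition}\label{three}
Let $P, Q, R$ be set partitions of $[n]$ of shapes $\lambda, \mu, \nu$. Suppose that for some $k \ge 1$
\begin{align}\label{key}
L_k(\lambda) + L_k(\nu) > L_{2k}(\mu') + (p-1)k^2.
\end{align}
Then $\sym_P\, \alt_Q\, \sym_R = 0$.
\end{proposition}

We start with its combinatorial part.

\begin{lemma}\label{count}
Under the same assumptions, suppose that $Q$ is transversal to both $P$ and $R$. Then some block of $P$ and some block of $R$ have at least $p$ common points.
\end{lemma}
\begin{proof}
Let $U$ be the union of $k$ largest blocks of $P$, and $W$ the union of $k$ largest blocks of $R$ (take all blocks if there are fewer than $k$). By transversality, a block $B$ of $Q$ has at most $k$ points in $U$ and at most $k$ points in $W$. Thus
$$
|U \cup W| \le \sum_{B \in Q} \min(|B|, 2k) = L_{2k}(\mu').
$$
By \eqref{key} we get
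$$
|U \cap W| = L_k(\lambda) + L_k(\nu) - |U \cup W| > (p-1)k^2.
$$
The set $U \cap W$ is a union of at most $k^2$ intersections of a block of $P$ with a block of $R$. One of them must have at least $p$ points.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{three}]
By Lemma~\ref{rules}(i) we may assume that $Q$ is transversal to $P$ and to $R$. Expand the middle factor:
$$
\sym_P\, \alt_Q\, \sym_R = \sum_{h \in S_Q} \sgn(h)\, \sym_P\, h\, \sym_R = \sum_{h \in S_Q} \sgn(h)\, h\, \sym_{h^{-1}P}\, \sym_R.
$$
For $h \in S_Q$, the set partition $h^{-1}P$ has shape $\lambda$ and is transversal to $h^{-1}Q = Q$. So Lemma~\ref{count} applies to the triple $h^{-1}P, Q, R$, and Lemma~\ref{rules}(ii) gives $\sym_{h^{-1}P}\, \sym_R = 0$. Thus every term of the sum vanishes.
\end{proof}

\subsection{The ideal}
Let $f^\lambda$ be the number of standard Young tableaux of shape $\lambda$. We denote by $\mathbb{P}$ and $\mathbb{E}$ the probability and expectation for the {\it Plancherel measure}, which gives $\lambda \vdash n$ the weight $(f^\lambda)^2/n!$.

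We use Murphy's basis theorem \cite{murphy}, \cite[Ch.~3]{mathas}. For each $\lambda \vdash n$, let $\mathfrak{t}^\lambda$ be the tableau filled with $1, \ldots, n$ row by row, and let $P_\lambda$ be its partition into rows. For a tableau $\mathfrak{t}$ of shape $\lambda$, let $w_{\mathfrak{t}} \in S_n$ take $\mathfrak{t}^\lambda$ to $\mathfrak{t}$. The theorem states that the elements
\begin{align}\label{murphy}
w_{\mathfrak{t}}\, \sym_{P_\lambda}\, w_{\mathfrak{u}}^{-1}, \qquad \lambda \vdash n, \quad \mathfrak{t}, \mathfrak{u} \text{ standard of shape } \lambda,
\end{align}
form a basis of $\mathbb{Z}[S_n]$, and hence of $\F[S_n]$.

\begin{proposition}\label{finite}
Let $k \ge 1$ be an integer and $a, b$ real numbers with $2a > b + (p-1)k^2$. Then $\F[S_n]$ has an ideal $J$ with $J^3 = 0$ and
$$
\codim J \le \big(\mathbb{P}(L_k < a) + \mathbb{P}(L_{2k} > b)\big)\, n!.
$$
\end{proposition}
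\begin{proof}
Define
\begin{align*}
K^+ &= \mathrm{span}\{\sym_P\, g : g \in S_n,\ P \text{ has a shape } \lambda \text{ with } L_k(\lambda) \ge a\},\\
K^- &= \mathrm{span}\{\alt_Q\, g : g \in S_n,\ Q \text{ has a shape } \mu \text{ with } L_{2k}(\mu') \le b\}.
\end{align*}
Both are ideals, since $S_n$ preserves shapes. A product of spanning elements can be rewritten as
$$
\sym_P\, g \cdot \alt_Q\, g' \cdot \sym_R\, g'' = \sym_P\, \alt_{gQ}\, \sym_{gg'R} \cdot g g' g'',
$$
which is zero by Proposition~\ref{three}. Hence $K^+ K^- K^+ = 0$, and $J = K^+ \cap K^-$ has cube zero.

The ideal $K^+$ contains all basis elements \eqref{murphy} with $L_k(\lambda) \ge a$. Therefore $\codim K^+ \le \mathbb{P}(L_k < a)\, n!$. Applying the automorphism $g \mapsto \sgn(g) g$ of $\F[S_n]$ to \eqref{murphy} gives a basis with antisymmetrizers in place of symmetrizers. Since $f^\mu = f^{\mu'}$, we obtain
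$$
\codim K^- \le \sum_{\mu\, :\, L_{2k}(\mu') > b} (f^\mu)^2 = \mathbb{P}(L_{2k} > b)\, n!.
$$
It remains to add the two bounds.
\end{proof}

\begin{remark}
Three pairwise transversal set partitions are the rows, columns and symbols of a partial latin square. For $p = 2$, Lemma~\ref{count} is therefore an obstruction to the existence of such squares. It is akin to the Gale--Ryser condition and to the wideness condition for latin tableaux \cite{cfgv}. Triples of Young subgroups with pairwise trivial intersections are also the subject of the barrier in \cite{bccgu}, where they are candidates for the TPP. Here they serve instead to control arbitrary subsets of $S_n$.
\end{remark}

\section{Bounding slice rank via increasing subsequences}

\subsection{The limit shape}
For $0 \le \theta \le \pi$, put
$$
u(\theta) = \frac{2}{\pi}(\sin\theta - \theta\cos\theta).
$$
Since $u'(\theta) = \frac{2}{\pi}\theta \sin\theta$, this function increases from $0$ to $2$. Define $r : [0,2] \to [0,2]$ by $r(u(\theta)) = u(\theta) + 2\cos\theta$.

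The theorem of Logan--Shepp \cite{ls} and Vershik--Kerov \cite{vk} (see also \cite[Ch.~1]{romik}) describes a Plancherel random Young diagram scaled by $1/\sqrt{n}$ in both directions. The area of its symmetric difference with the region
$$
\Omega = \{(s, y) : 0 \le s \le 2,\ 0 \le y \le r(s)\}
$$
tends to $0$ in probability, where $s$ is the scaled index of a row. Put
$$
\Phi(\kappa) := \int_0^\kappa r(s)\, ds, \qquad 0 \le \kappa \le 2.
$$

\begin{lemma}\label{conc}
(i) If $k/\sqrt{n} \to \kappa \in (0,2]$, then $\mathbb{E} L_k = (\Phi(\kappa) + o(1))\, n$.

(ii) For all $k, n$ and $\eta > 0$, each of $\mathbb{P}(L_k \ge \mathbb{E} L_k + \eta n)$ and $\mathbb{P}(L_k \le \mathbb{E} L_k - \eta n)$ is at most $e^{-2\eta^2 n}$.
\end{lemma}
\begin{proof}
(i) The number $L_k/n$ is the area of the part of the scaled diagram with $s \le k/\sqrt{n}$. So it tends to $\Phi(\kappa)$ in probability, and it lies in $[0,1]$.

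(ii) We use the standard bounded differences argument, cf.\ \cite{frieze}. The Robinson--Schensted shape $\lambda$ of a uniform permutation has the Plancherel distribution. By Greene's theorem \cite{greene}, $L_k(\lambda)$ is the largest size of a union of $k$ increasing subsequences. Generate the permutation from $n$ independent uniform points of $[0,1]^2$. Then $L_k$ is the largest number of these points covered by $k$ increasing chains, and moving one point changes it by at most $1$. The claim follows from McDiarmid's inequality \cite{mcd}.
\end{proof}

Now we check that $\Omega$ satisfies the scaled form of \eqref{key}. Define
$$
\delta_p := \max_{0 \le \kappa \le 1} \left(2\Phi(\kappa) - \Phi(2\kappa) - (p-1)\kappa^2\right).
$$

\begin{lemma}\label{gap}
We have $\delta_p \ge \beta p^{-5}$ for an absolute constant $\beta > 0$. Moreover, $\delta_2 > 0.077$.
\end{lemma}
\begin{proof}
As $\theta \to 0$, we have $u(\theta) = \frac{2}{3\pi}\theta^3 + O(\theta^5)$ and $r(u(\theta)) = 2 - \theta^2 + O(\theta^3)$. Hence $r(s) = 2 - (3\pi s/2)^{2/3} + O(s)$, and
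$$
\Phi(\kappa) = 2\kappa - \alpha \kappa^{5/3} + O(\kappa^2), \qquad \alpha = \tfrac{3}{5}(3\pi/2)^{2/3}.
$$
So with $\alpha' = (2^{5/3} - 2)\alpha > 0$ and an absolute constant $C \ge \alpha'$, we have
$$
2\Phi(\kappa) - \Phi(2\kappa) - (p-1)\kappa^2 \ge \alpha' \kappa^{5/3} - C p\, \kappa^2, \qquad 0 \le \kappa \le 1.
$$
At $\kappa = (\alpha'/(2Cp))^3$ the right side equals $\frac{1}{2}\alpha' \kappa^{5/3}$, which proves the first claim.

For the second claim, integration gives
$$
\Phi(u(\theta)) = \frac{u(\theta)^2}{2} + \gamma(\theta), \qquad \gamma(\theta) = \frac{\sin 2\theta - 2\theta\cos 2\theta}{2\pi}.
$$
Since $\gamma'(\theta) = \frac{2}{\pi}\theta \sin 2\theta$, the maximum of $\gamma$ on $[0,\pi]$ is $\gamma(\pi/2) = 1/2$. In particular, $\Phi(2\kappa) \le 2\kappa^2 + 1/2$. Take $\theta = 2\pi/5$ and $\kappa = u(\theta)$. Then $\kappa < 0.3583$ and $\gamma(\theta) > 0.4171$, so
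$$
\delta_2 \ge 2\gamma(\theta) - \tfrac{1}{2} - 2\kappa^2 > 0.077. \qedhere
$$
\end{proof}

\subsection{The main bound}
\begin{theorem}\label{main}
Let $\F$ have characteristic $p > 0$ and fix $0 < c_p < 2\delta_p^2/9$. For all $n \ge n_0(p, c_p)$, the algebra $\F[S_n]$ has an ideal $J$ with $J^3 = 0$ and $\codim J \le e^{-c_p n}\, n!$. In particular, $\srank(T^d_{S_n}) \le 3e^{-c_p n}\, n!$ for all $d \ge 3$. One can take $c_2 = 1/760$.
\end{theorem}
\begin{proof}
Let $\kappa$ attain the maximum defining $\delta_p$; by Lemma~\ref{gap} we have $\delta_p > 0$ and so $\kappa > 0$. Choose $\eta > 0$ with $c_p < 2\eta^2$ and $3\eta < \delta_p$. Put
$$
k = \lfloor \kappa\sqrt{n} \rfloor, \qquad a = \mathbb{E} L_k - \eta n, \qquad b = \mathbb{E} L_{2k} + \eta n.
$$
By Lemma~\ref{conc}(i),
$$
2a - b - (p-1)k^2 = (\delta_p - 3\eta + o(1))\, n,
$$
which is positive for large $n$. Proposition~\ref{finite} and Lemma~\ref{conc}(ii) now give an ideal with cube zero and codimension at most $2e^{-2\eta^2 n}\, n!$. For large $n$ this is at most $e^{-c_p n}\, n!$. The slice rank bound follows from Proposition~\ref{ideal}. Finally, $2 \cdot 0.077^2/9 > 1/760$.
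\end{proof}

\begin{corollary}\label{powers}
Let $\F = \F_2$ and let $n$ be larger than an absolute constant. If a finite group $G$ has a normal subgroup isomorphic to $A_n^m$, then $\srank(T^d_G) \le 3e^{-nm/2400}\, |G|$ for all $d \ge 3$.
\end{corollary}
\begin{proof}
Apply Proposition~\ref{extend} with $\epsilon = e^{-n/760}$, and then Proposition~\ref{ideal}. For large $n$ we have $3e^{-n/2280} \le e^{-n/2400}$.
\end{proof}

\begin{remark}
The cube in Theorem~\ref{main} cannot be lowered to a square. If $J^2 = 0$, then $J$ is isotropic for the nondegenerate bilinear form given by the coefficient of $1$ in a product, so $\dim J \le n!/2$. Positive characteristic is also needed, since a semisimple algebra has no nonzero nilpotent ideals.
\end{remark}

\section{Colored product-ordered sets}

\subsection{Upper bounds}
The following is the noncommutative version of a definition from \cite{ay}. Let $\mathcal{P}$ be a poset on $[d]$ whose Hasse diagram is connected. A {\it $d$-colored product-ordered set} of size $N$ in $G$ is an array $(g^{(\ell)}_i)_{\ell \in [d], i \in [N]}$ of elements of $G$ such that $g^{(1)}_i \cdots g^{(d)}_i = 1$ for all $i$, and
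$$
g^{(1)}_{i_1} \cdots g^{(d)}_{i_d} = 1 \implies i_a \le i_b \text{ whenever } a <_{\mathcal{P}} b.
$$
Tricolored product-free sets are a special case with $d = 3$.

\begin{lemma}\label{lowerrank}
If $G$ has a $d$-colored product-ordered set of size $N$, then $N \le \srank(T^d_G)$ over $\F_2$. In particular, $M(G) \le \srank(T^3_G)$ over $\F_2$.
\end{lemma}
\begin{proof}
Let $T(i_1, \ldots, i_d) = T^d_G(g^{(1)}_{i_1}, \ldots, g^{(d)}_{i_d})$. Substituting into a slice decomposition shows that $\srank(T) \le \srank(T^d_G)$. The tensor $T$ is in $\mathcal{P}$-echelon form in the sense of \cite{ay} (see also \cite{an}), with ones on the diagonal. We use two results of \cite{ay}. First, the hyperdeterminant of a tensor in echelon form is the product of its diagonal entries, so $\det(T) = 1$. Second, in characteristic $p$ a tensor on $[N]^d$ with nonzero hyperdeterminant has partition rank, and hence slice rank, at least $N/(p-1)$. For $p = 2$ this gives $\srank(T) \ge N$.
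\end{proof}

\begin{theorem}\label{match}
For large $n$ and all $d \ge 3$, every $d$-colored product-ordered set in $S_n$ has size at most $3e^{-n/760}\, n!$. Moreover, for large $n$,
$$
e^{-(2 - \log 2 + o(1))n}\, n! \le M(S_n) \le e^{-n/800}\, n!.
$$
\end{theorem}

The upper bounds follow from Lemma~\ref{lowerrank} and Theorem~\ref{main}. We prove the lower bound in Sec.~\ref{seclower}.

Write $\cl(G)$ for the number of conjugacy classes of $G$. Recall that $\cl(S_n) = e^{O(\sqrt{n})}$.

\begin{corollary}\label{roth}
Let $n$ be large. If $A \subseteq S_n$ contains no distinct $x, y, z$ with $xz = y^2$, then $|A| \le e^{-n/1600}\, n!$.
\end{corollary}
\begin{proof}
Let $q(g)$ be the number of square roots of $g$ in $S_n$. All irreducible representations of $S_n$ are real, so the Frobenius--Schur formula gives $q = \sum_\chi \chi$. Hence $\sum_g q(g)^2 = n!\, \cl(S_n)$. Choose $A' \subseteq A$ containing exactly one square root of each element of $\{x^2 : x \in A\}$. By the Cauchy--Schwarz inequality,
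$$
|A|^2 \le |A'| \cdot n!\, \cl(S_n).
$$
Suppose $xz = y^2$ with $x, y, z \in A'$. By assumption, two of the three elements coincide. If $y$ equals $x$ or $z$, then all three are equal. If $x = z$, then $x^2 = y^2$, and again all three are equal by the choice of $A'$. So the triples $(x, x, x^{-2})$, $x \in A'$, form a tricolored product-free set. Thus $|A'| \le 3e^{-n/760}\, n!$, and the result follows.
\end{proof}

\subsection{The lower bound}\label{seclower}
\begin{definition}[\cite{cu, cksu}]\label{defstpp}
Triples $(X_i, Y_i, Z_i)$ of nonempty subsets of $G$ have the {\it STPP} if, for all $x \in X_i$, $y \in Y_i$, $y' \in Y_j$, $z \in Z_j$, $z' \in Z_k$, $x' \in X_k$,
$$
(x^{-1}y)(y'^{-1}z)(z'^{-1}x') = 1 \implies i = j = k,\ x = x',\ y = y',\ z = z'.
$$
\end{definition}

This property is preserved by the cyclic shift $(X_i, Y_i, Z_i) \mapsto (Y_i, Z_i, X_i)$. Given STPP constructions in $G$ and $H$, the Cartesian products of their triples have the STPP in $G \times H$.

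The next lemma is the construction of Ruzsa and Szemer\'edi \cite{rs}; its relation to the STPP is known, cf.\ \cite{bccgnsu}.

\begin{lemma}\label{behrend}
Suppose $G$ has an STPP construction with $L$ triples in which all sets have size $N$. Then $M(G) \ge L N^2 e^{-C\sqrt{\log N}}$ for an absolute constant $C$.
\end{lemma}
\begin{proof}
For $N \le 2$ it is enough to take one element of each set, so let $h = \lfloor N/3 \rfloor \ge 1$. By Behrend's theorem \cite{behrend}, there is a set $D \subseteq [h]$ without three-term progressions such that $|D| \ge h e^{-O(\sqrt{\log h})}$. In each triple, enumerate the three sets as $(x_a), (y_a), (z_a)$ with $a \in [N]$, and form
$$
\left(x_a^{-1}\, y_{a + b},\ \ y_{a+b}^{-1}\, z_{a + 2b},\ \ z_{a+2b}^{-1}\, x_a\right), \qquad a \in [h],\ b \in D.
$$
Each of these has product $1$. Suppose that a first, a second and a third component, with parameters $(a_1,b_1)$, $(a_2,b_2)$, $(a_3,b_3)$, have product $1$. By the STPP they come from the same triple of sets, and
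$$
a_1 + b_1 = a_2 + b_2, \qquad a_2 + 2b_2 = a_3 + 2b_3, \qquad a_3 = a_1.
$$
This gives $b_1 + b_2 = 2b_3$. Hence $b_1 = b_2 = b_3$ and $a_1 = a_2 = a_3$. We have obtained a tricolored product-free set of size $L h |D|$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{match}]
Let $\ell$ be maximal with $n' = \ell(\ell+1)/2 \le n$. View $S_{n'} \le S_n$ as acting on a triangular array with side $\ell$. Cohn and Umans \cite{cu} showed that the three Young subgroups preserving the lines parallel to the three sides have the TPP. Each of them has order $N = 1!\, 2! \cdots \ell!$. Since $\ell = \sqrt{2n} + O(1)$, Stirling's formula gives
$$
2\log N = n \log(2n) - 3n + O(\sqrt{n}\log n) = \log n! - (2 - \log 2)\, n + o(n).
$$
Now apply Lemma~\ref{behrend} with $L = 1$, noting that $\sqrt{\log N} = o(n)$.
\end{proof}

\begin{remark}
By Tao's lemma on diagonal tensors, $\srank(T^3_{S_n}) \ge M(S_n)$ over any field. Hence $\srank(T^3_{S_n}) = e^{-\Theta(n)}\, n!$ in each fixed positive characteristic.
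\end{remark}

\section{Matrix multiplication}

For an STPP construction $(X_i, Y_i, Z_i)$, we put $v_i = |X_i|\, |Y_i|\, |Z_i|$ and $V = \sum_i v_i^{2/3}$. For every $t \ge 2$ we have
\begin{align}\label{norms}
\sum_i v_i^{t/3} \le V^{t/2}.
\end{align}

\begin{theorem}\label{barrier}
There is $n_0$ such that the following holds for all $n \ge n_0$, $m \ge 1$ and all groups $A_n^m \le G \le S_n \wr S_m$. Every STPP construction in $G$ satisfies $V \le e^{-nm/2400}\, |G|$, and
$$
\sum_i v_i^{t/3} \le \sum_\chi \chi(1)^t \qquad \text{ for all } t \ge 2.
$$
\end{theorem}

We need the following version of the tensor power argument from \cite{bccgnsu}.

\begin{lemma}\label{tensorpower}
Suppose that $M(G^k) = O(B^k)$ as $k \to \infty$. Then every STPP construction in $G$ satisfies $V \le B$.
\end{lemma}
\begin{proof}
Let the construction have $h$ triples. The multinomial expansion of $V^k$ has at most $(k+1)^h$ terms. So there are $k_1, \ldots, k_h \ge 0$ with sum $k$ such that
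$$
L N^{2/3} \ge \frac{V^k}{(k+1)^h}, \qquad \text{ where } L = \binom{k}{k_1, \ldots, k_h}, \quad N = \prod_i v_i^{k_i}.
$$
In $G^k$, take the $L$ Cartesian products in which the $i$-th triple is used $k_i$ times for each $i$. They have the STPP. They all have the same three set sizes, and the product of these sizes is $N$. Multiplying this construction by its two cyclic shifts gives an STPP construction in $G^{3k}$ with $L^3$ triples, in which all sets have size $N \le |G|^{3k}$. By Lemma~\ref{behrend},
$$
M(G^{3k}) \ge L^3 N^2 e^{-O(\sqrt{k})} \ge V^{3k}\, (k+1)^{-3h}\, e^{-O(\sqrt{k})}.
$$
Take $3k$-th roots and let $k \to \infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{barrier}]
The group $G^k$ has the normal subgroup $A_n^{mk}$. By Corollary~\ref{powers} and Lemma~\ref{lowerrank},
$$
M(G^k) \le 3\left(e^{-nm/2400}\, |G|\right)^k
$$
for all $k$. So Lemma~\ref{tensorpower} gives the bound on $V$.

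Next we count conjugacy classes. We have $\cl(G) \le \cl(H)\, \cl(G/H)$ for a normal subgroup $H$ \cite{gallagher}, and every subgroup of $S_r$ has at most $5^{r-1}$ classes \cite{kr}. The quotient $G/A_n^m$ embeds in $S_2 \wr S_m \le S_{2m}$, and $\cl(A_n) \le 2\,\cl(S_n)$. Therefore
$$
\cl(G) \le \left(50\, \cl(S_n)\right)^m \le e^{nm/2400}
$$
once $n$ exceeds an absolute constant. Let $D$ be the largest degree of an irreducible character of $G$. Then $D^2 \ge |G|/\cl(G) \ge V$, and \eqref{norms} gives
$$
\sum_i v_i^{t/3} \le V^{t/2} \le D^t \le \sum_\chi \chi(1)^t. \qedhere
$$
\end{proof}

\begin{corollary}\label{simple}
There is an absolute constant $\varepsilon > 0$ such that \eqref{cuineq} gives no bound better than $\omega \le 2 + \varepsilon$ in either of the following cases:
\begin{itemize}
\item[(i)] an STPP construction in $S_n^m$ or $A_n^m$, for any $n$ and $m$;
\item[(ii)] a TPP triple in any finite simple group.
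\end{itemize}
\end{corollary}
\begin{proof}
First fix a nontrivial finite group $H$. Sawin \cite{sawin} proved that $M(H^k) \le B^k$ for all $k$ and some $1 \le B < |H|$. By Lemma~\ref{tensorpower}, every STPP construction in $H^m$ has $V \le B^m$. Choose $\varepsilon_H > 0$ with $B^{1 + \varepsilon_H/2} \le |H|$. For $2 \le t \le 2 + \varepsilon_H$, by \eqref{norms} we have $\sum_i v_i^{t/3} \le |H|^m \le \sum_\chi \chi(1)^t$. So the powers of $H$ give no bound better than $2 + \varepsilon_H$.

This covers the finitely many groups $S_n$, $A_n$ with $n < n_0$, and Theorem~\ref{barrier} covers the rest. This proves (i).

For (ii) we use the classification of finite simple groups. In an abelian group, the TPP makes the product map on $X \times Y \times Z$ injective, so $|X|\,|Y|\,|Z| \le |G|$ and no bound below $3$ results. Alternating groups are covered by (i). For groups of Lie type, the assertion with a uniform $\varepsilon$ is proved in \cite{bcgpu}. Only finitely many groups remain, and the first paragraph applies to each of them.
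\end{proof}

\begin{remark}
The nontrivial bounds on $\omega$ in \cite{cksu} come from abelian groups and from wreath products $H \wr S_n$ with $H$ abelian. There $S_n$ is only a quotient, so Theorem~\ref{barrier} does not apply to them.
\end{remark}

\section{On the exponential rate}
Theorem~\ref{match} shows that, asymptotically, $\frac{1}{n}\log(n!/M(S_n))$ lies between $1/760$ and $2 - \log 2 \approx 1.307$. We did not optimize the first constant. The second comes from explicit sets, and it is not clear that any argument through slice rank can reach the true value.

\begin{problem}
Do the sequences $\frac{1}{n}\log(n!/M(S_n))$ and, over $\F_2$, $\frac{1}{n}\log(n!/\srank(T^3_{S_n}))$ converge? If so, are their limits equal?
\end{problem}

For cap-set-type problems in $\F_p^n$, the tricolored rate is known to agree with the slice rank bound. For $S_n$, Section~\ref{secyoung} suggests a variational problem as a first step: find the least unlikely Plancherel shapes that occur as the row, column and symbol frequencies of a partial latin square.

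\end{document}
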